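\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[british]{babel}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\V{\mathsf{V}}
\def\M{\mathsf{M}}
\def\eps{\varepsilon}
\def\dint{\,\textup{d}}
\def\one{\mathbf{1}}

\begin{document}

\title{\bfseries Simplices maximise the expected volume\\ of random polytopes with many points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K_n$ be the convex hull of $n$ independent uniform points in a convex body $K\subset\RR^d$ of volume one. The expected volume of $K_n$ is smallest for ellipsoids. The simplex conjecture, which originates in Sylvester's four-point problem, asserts that it is largest for simplices. We prove this conjecture in every dimension for all but finitely many $n$: there is $n_0(d)$ such that for each $n\geq n_0(d)$ the simplices are the only maximisers among all convex bodies. The inequality comes with a stability term, extends to higher moments, and shows that simplices minimise the expected number of vertices. We also prove the conjecture for all $n\geq d+1$ in a neighbourhood of the simplex that does not depend on $n$. The proofs rest on a sharp inequality between the zonoid depth in a convex body and the zonoid depth in its sections.

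\medskip\noindent
{\bf Keywords}. Convex hull, expected volume, random polytope, simplex conjecture, Sylvester's problem, Ulam floating body, zonoid depth.\\
{\bf MSC 2020}. 52A22, 52A40, 60D05.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K\subset\RR^d$, $d\geq2$, be a convex body and let $X_1,\ldots,X_n$, $n\geq d+1$, be independent uniform points in $K$. Write $K_n=[X_1,\ldots,X_n]$ for their convex hull and $|\cdot|$ for volume. The object of this paper is the affine invariant
$$
\V_n(K)=\frac{\EE|K_n|}{|K|}.
$$
For the ball, $\V_n$ is given by the case $\beta=0$ of the exact formulae of Kabluchko, Temesvari and Th\"ale \cite{KTT} for beta-polytopes. By a theorem of Groemer \cite{Groemer}, this is the smallest possible value. The largest value is the subject of the \emph{simplex conjecture}: if $\Delta$ is a $d$-dimensional simplex, then
\begin{equation}\label{eq:conj}
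\V_n(K)\leq \V_n(\Delta)\qquad\text{for all convex bodies }K\subset\RR^d .
\end{equation}
Our aim is to prove \eqref{eq:conj}, together with its equality case,
\begin{itemize}
\item[(a)] for all convex bodies, as soon as $n\geq n_0(d)$;
\item[(b)] for all $n\geq d+1$, if $K$ lies in a fixed neighbourhood of the simplex.
\end{itemize}

The problem has a long history. The case $d=2$, $n=3$ is Blaschke's solution \cite{Blaschke} of Sylvester's four-point problem. Dalla and Larman \cite{DallaLarman} proved \eqref{eq:conj} for all $n$ in the plane, and for polytopes with $d+2$ vertices. The planar equality case is due to Giannopoulos \cite{Giannopoulos}. Campi, Colesanti and Gronchi \cite{CCG} treated higher moments in the plane and found necessary conditions for maximisers in higher dimensions. For $n=d+1$ the conjecture implies the slicing theorem of Klartag and Lehec \cite{KlartagLehec}. To the best of our knowledge, the maximisers of $\V_n$ have not been determined for any pair $(d,n)$ with $d\geq3$.

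The closest earlier result is that of B\'ar\'any and Buchta \cite{BaranyBuchta}. They showed that simplices minimise the leading asymptotic term of $1-\V_n(K)$ as $n\to\infty$. Hence \eqref{eq:conj} holds for each fixed $K$ beyond a threshold depending on $K$. This does not identify the maximiser for any $n$, since the competitor may change with $n$. A body that differs from a simplex by a set of volume about $1/n$ is already indistinguishable from it in the leading term, although such a perturbation is too large to be linearised.

We first express $\V_n(K)$ through the zonoid depth of Koshevoy and Mosler \cite{KoshevoyMosler}. Its level sets are the Ulam floating bodies \cite{HSW}, or Dupin's centroid bodies, which Aiger \cite{Aiger} recently used to prove the monotonicity of expected face numbers in $\RR^3$. We then distinguish three ranges of the distance from $K$ to a simplex. Very small perturbations are controlled by a correlation inequality. Large ones are treated by a sharp form of the slicing induction of B\'ar\'any and Larman \cite{BaranyLarman}. In the critical range between the two, we compare $K$ with the simplex along the lines through each vertex, and glue these $d+1$ comparisons with slowly varying weights.

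Section \ref{sec:main} states the results and Section \ref{sec:special} records special cases. Section \ref{sec:aux} provides the tools. The three ranges are treated in Sections \ref{sec:small}, \ref{sec:critical} and \ref{sec:large}, and the proofs are completed in Section \ref{sec:proofs}.

\section{Main results}\label{sec:main}

\subsection{Expected volumes}

Define the \emph{defect} of a convex body $K$ by
$$
\eps(K)=\min\Big\{1-\frac{|K|}{|S|}: S\supset K\text{ is a simplex}\Big\}.
$$
This is a continuous affine invariant which vanishes precisely for simplices.

\begin{theorem}\label{thm:main}
For every $d\geq2$ there are $n_0(d)$ and $c_d>0$ such that, for all $n\geq n_0(d)$ and all convex bodies $K\subset\RR^d$,
$$
\V_n(K)\leq \V_n(\Delta)-c_d\min\Big\{\eps(K),\frac1{n(\log n)^{2d}}\Big\}.
$$
In particular, for every $n\geq n_0(d)$ the maximisers of $\V_n$ are exactly the simplices.
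\end{theorem}

Close to the simplex, no restriction on $n$ is needed.

\begin{theorem}\label{thm:local}
For every $d\geq2$ there is $\eps_d>0$ such that $\V_n(K)<\V_n(\Delta)$ for all $n\geq d+1$ and all convex bodies $K\subset\RR^d$ with $0<\eps(K)\leq\eps_d$.
\end{theorem}

\begin{remark}
We do not prove the full conjecture. The case $n<n_0(d)$, $\eps(K)>\eps_d$ is left open, and with it the global problem for $n=d+1$. We give no estimate of $n_0(d)$.
\end{remark}

\subsection{Vertex numbers and higher moments}

Write $\mathbf f_k(P)$ for the number of $k$-dimensional faces of a polytope $P$.

\begin{corollary}\label{cor:vertices}
If $n>n_0(d)$ and $K\subset\RR^d$ is not a simplex, then $\EE\mathbf f_0(K_n)>\EE\mathbf f_0(\Delta_n)$.
\end{corollary}

\begin{corollary}\label{cor:moments}
For every $p\geq1$ there is $n_0(d,p)$ such that, for all $n\geq n_0(d,p)$, the maximisers of $\EE|K_n|^p/|K|^p$ among the convex bodies in $\RR^d$ are exactly the simplices.
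\end{corollary}

\section{Special cases}\label{sec:special}

\subsection{The ball and the simplex}

Let $F$ be the distribution function of one coordinate of a uniform point in the unit ball. Combining \cite{Groemer}, \cite{KTT} and Theorem \ref{thm:main}, we obtain for $n\geq n_0(d)$ the sharp bounds
$$
\frac{(d+1)^2}{2^{d+1}\pi^{\frac{d+1}2}}\binom n{d+1}
\left(\frac{\Gamma(\frac{d+2}2)}{\Gamma(\frac{d+3}2)}\right)^{d+1}
\int_{-1}^1(1-h^2)^{\frac{d^2+2d-1}2}F(h)^{n-d-1}\dint h
\ \leq\ \V_n(K)\ \leq\ \V_n(\Delta).
$$
The right-hand side is described by the theorem of Affentranger and Wieacker \cite{AW}:
\begin{equation}\label{eq:AW}
1-\V_n(\Delta)=\frac{d}{(d+1)^{d-2}}\,\frac{(\log n)^{d-1}}n+O\Big(\frac{(\log n)^{d-2}}n\Big).
\end{equation}

\subsection{Dimension three}

\begin{corollary}
In dimension $d=3$ and for $n>n_0(3)$, tetrahedra are the only minimisers of each of $\EE\mathbf f_0(K_n)$, $\EE\mathbf f_1(K_n)$ and $\EE\mathbf f_2(K_n)$.
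\end{corollary}

\begin{proof}
Almost surely $K_n$ is simplicial, so $\mathbf f_1=3\mathbf f_0-6$ and $\mathbf f_2=2\mathbf f_0-4$. Apply Corollary \ref{cor:vertices}.
\end{proof}

The extremal values are known exactly from the work of Buchta and Reitzner \cite{BuchtaReitzner}.

\section{Auxiliary results}\label{sec:aux}

Positive constants $c,C$ depend only on $d$, unless indicated otherwise, and may change from line to line. We write $a\asymp b$ if $cb\leq a\leq Cb$. The symbols $O$ and $o$ are uniform in $K$. Inequalities between vectors are coordinatewise, and $\one=(1,\ldots,1)$. A \emph{cap} of $K$ is its intersection with a closed half-space. We put
$$
L=\log n,\qquad \M_n(K)=1-\V_n(K).
$$
Standard facts from convex geometry can be found in \cite{Schneider}.

\subsection{Zonoid depth}

Let $K\subset\RR^d$, $d\geq1$, be a closed convex set with interior points and without lines. The \emph{depth} $v_K(x)$ is the supremum of $\int f$ over all measurable $f:K\to[0,1]$ with bounded support and barycentre $x$. It is zero outside the interior of $K$.

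\begin{lemma}\label{lem:depth}
Let $x$ be an interior point of $K$.
\begin{itemize}
\item[(a)] We have $v_K(x)=\min\{\int_K\lambda_+:\lambda\text{ affine},\ \lambda(x)=1\}$. For a minimiser $\lambda$, the set $A=K\cap\{\lambda\geq0\}$ is a convex body with centroid $x$. This set, and every bounded cap with centroid $x$, has volume $v_K(x)$.
\item[(b)] An affine function which is non-negative on $A$ is bounded there by $d+1$ times its value at $x$. In particular, $\lambda\leq d+1$ on $K$, and $\lambda(x')\geq\frac12$ whenever $x+2d(x-x')\in K$.
\item[(c)] The function $1/v_K$ is convex in the interior of $K$, and $\lambda/v_K(x)$ supports it at $x$.
\end{itemize}
\end{lemma}

We call $\lambda$ and $A$ \emph{optimal} at $x$.

\begin{proof}
If $f$ has barycentre $x'$, then $\lambda(x')\int f=\int f\lambda\leq\int_K\lambda_+$ for every affine $\lambda$. Equality holds if $f$ is the indicator of $K\cap\{\lambda\geq0\}$. Now consider
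$$
\xi\mapsto\int_K(1+\langle\xi,w-x\rangle)_+\dint w .
$$
This function is convex, lower semicontinuous and coercive. It is finite exactly on the non-empty open set of those $\xi$ for which the corresponding set $A$ is bounded, and its gradient there is $\int_A(w-x)\dint w$. This proves (a) and (c). Part (b) follows from the classical inclusion $x-(A-x)/d\subset A$.
\end{proof}

By (a), the depth in the orthant is
\begin{equation}\label{eq:orthant}
v_{\RR_+^d}(x)=\omega_d\,x_1\cdots x_d,\qquad \omega_d=\frac{(d+1)^d}{d!}.
\end{equation}
We write $u_K=v_K/\omega_d$, where $d$ is the dimension of $K$.

For a convex body $K$ and $0<t\leq|K|$, the set $\{v_K\geq t\}$ consists of the barycentres of all $f:K\to[0,1]$ of mass $t$. It is compact and convex. Its support function in direction $\xi$ is the mean of $\langle\xi,\cdot\rangle$ over the cap of volume $t$ on which this functional is largest.

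\subsection{A formula for the expected volume}

Let $\varphi$ be the distribution function with density
$$
\varphi'(s)=\frac{n!}{d!\,(n-d-1)!}\,s^d(1-s)^{n-d-1},\qquad 0<s<1,
$$
and let $\psi=1-\varphi$. For large $n$ and $s>0$,
\begin{equation}\label{eq:phi}
\psi(s)+s\varphi'(s)+\frac{\varphi'(s)}{n^2s}+\frac{|\varphi''(s)|}{n^2}\leq Ce^{-ns/4},
\qquad\text{and}\qquad \varphi'(s)\asymp n\ \text{ if }s\asymp\frac1n.
\end{equation}

\begin{proposition}\label{prop:formula}
For every convex body $K$ we have $\EE|K_n|=\int_K\varphi\big(v_K(x)/|K|\big)\dint x$.
\end{proposition}

\begin{proof}
Assume $|K|=1$ and write $\hat x=(1,x)$. Give the points $X_i$ independent standard normal heights $N_i$, with distribution function $\Phi$. The function $\Theta(\xi)=\EE(\langle\xi,\hat X_1\rangle-N_1)_+$ on $\RR^{d+1}$ is smooth with positive definite Hessian. Its recession function is the support function of
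$$
Z=\Big\{\int_Kf(x)\hat x\dint x:\ 0\leq f\leq1\Big\}.
$$
Hence $\nabla\Theta$ is a diffeomorphism onto the interior of $Z$. The first coordinate $t(\xi)$ of $\nabla\Theta(\xi)$ equals $\PP(N_1<\langle\xi,\hat X_1\rangle)$. By the Cauchy--Binet formula,
$$
(d+1)!\,\det\nabla^2\Theta(\xi)=\EE\Big[\det(\hat X_1,\ldots,\hat X_{d+1})^2\prod_{i=1}^{d+1}\Phi'(\langle\xi,\hat X_i\rangle)\Big].
$$
The lower facets of the lifted points project onto a triangulation of $K_n$. We sum the volumes $|\det|/d!$ of its simplices, and substitute $N_i=\langle\xi,\hat X_i\rangle$ for the heights of the $d+1$ vertices of a simplex. The Jacobian supplies a second factor $|\det|$, so that
$$
\EE|K_n|=(d+1)\binom n{d+1}\int_{\RR^{d+1}}(1-t(\xi))^{n-d-1}\det\nabla^2\Theta(\xi)\dint\xi .
$$
This is an integral over $Z$, whose section at height $t$ is the dilate $t\{v_K\geq t\}$. Thus $\EE|K_n|=\int_0^1\varphi'(t)|\{v_K\geq t\}|\dint t$, as claimed.
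\end{proof}

\subsection{Depth in sections}

\begin{lemma}\label{lem:fibre}
Let $D\subset\RR^m$ and $K\subset D\times\RR^k$ be closed convex sets with interior points and without lines. Put $K(y)=\{\zeta:(y,\zeta)\in K\}$. At every interior point of $K$,
$$
v_K(y,\zeta)\leq v_{D\times\RR_+^k}(y,\one)\,u_{K(y)}(\zeta).
$$
Equality holds for $K=D\times\RR_+^k$.
\end{lemma}

\begin{proof}
The equality case follows by scaling the last $k$ coordinates. Let $A\subset K$ be optimal at $(y,\zeta)$, and let $Y$ be the first component of a uniform point in $A$. Put $s(y')=|A(y')|^{1/k}$ and $\bar s=\EE s(Y)$.

Fix $\xi\in\RR^k\setminus\{0\}$. For $0<s\leq s(y')$ let $q(y',s)$ be the level for which $A(y')\cap\{\langle\xi,\cdot\rangle\geq q\}$ has volume $s^k$. By the Brunn--Minkowski inequality, $q$ is concave on a convex domain. Since $A$ has centroid $(y,\zeta)$, Jensen's inequality yields
$$
\langle\xi,\zeta\rangle=\EE\int_0^1q\big(Y,\tau^{1/k}s(Y)\big)\dint\tau\leq\int_0^1q\big(y,\tau^{1/k}\bar s\big)\dint\tau .
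$$
The right-hand side is the support function of $\{v_{A(y)}\geq\bar s^k\}$. As $\xi$ is arbitrary, $\bar s^k\leq v_{A(y)}(\zeta)\leq v_{K(y)}(\zeta)$.

Now replace each section $A(y')$ by the simplex of the same volume that has the form $\{\zeta'\geq0:\sum\zeta_i'\leq\text{const}\}$. Its centroid is $\omega_k^{-1/k}s(y')\one$. The resulting subset of $D\times\RR_+^k$ has volume $|A|$ and centroid $(y,\omega_k^{-1/k}\bar s\one)$. Therefore $|A|\leq v_{D\times\RR_+^k}(y,\one)\bar s^k/\omega_k$.
\end{proof}

The next lemma says that the bounds obtained from two different directions cannot both be sharp, unless the set looks like a quadrant.

\begin{lemma}\label{lem:planar}
Let $P\subset\RR_+^2$ be closed and convex, with $(1,1)$ in its interior and $(4,1),(1,4)\in P$. Put $\rho_1=\min\{a:(a,1)\in P\}$ and $\rho_2=\min\{a:(1,a)\in P\}$. Then
$$
u_P(1,1)\leq\max\{1-\rho_1,1-\rho_2\}\,\big(1-c\max\{\rho_1,\rho_2\}\big).
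$$
\end{lemma}

\begin{proof}
Let $\rho=\min\rho_i$, $\rho^*=\max\rho_i$ and $\beta=1-\rho$. Lemma \ref{lem:fibre} gives $u_P(1,1)\leq1-\rho^*\leq(1-\rho^*/2)^2$, which suffices if $\rho\leq\rho^*/2$. It is therefore enough to prove $u_P(1,1)\leq\beta(1-c\rho)$.

Move the origin to $(1,1)$. Then there are $s,s'$ such that all $x\in P$ satisfy
$$
x_1\geq-1,\qquad x_2\geq-1,\qquad x_1+sx_2\geq-\beta,\qquad x_2+s'x_1\geq-\beta .
$$
Since $(3,0),(0,3)\in P$, we have $s,s'\geq-\frac13$. By symmetry assume $|s|\geq|s'|$. In the coordinates $p=(x_1+sx_2)/\beta$ and $q=x_2$, the area element is $\beta\dint p\dint q$. The constraints become $p,q\geq-1$ and
$$
\beta(p+1)\geq sq-\rho,\qquad (1-ss')(q+1)\geq\rho-ss'-s'\beta p .
$$
The positive part of $\lambda=1-p-q$ has integral $\omega_2$ over the quadrant $\{p,q\geq-1\}$. By Lemma \ref{lem:depth}(a), it remains to find a rectangle in this quadrant, of area at least $c\rho$, which misses $P$ and on which $\lambda\geq c$.
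\begin{itemize}
\item If $s^2\leq\rho/2$, take $|p|\leq1$, $s'p\leq0$ and $0\leq q+1<\rho/3$.
\item If $s>\sqrt{\rho/2}$, then $s>0.7\rho$. Take $0\leq p+1\leq\rho/10$ and $1.6\leq q\leq1.8$.
\item If $s<-\sqrt{\rho/2}$, then $\rho<2s^2\leq\frac23|s|$. Take $0\leq p+1\leq\rho/10$ and $-1\leq q\leq-0.8$.\qedhere
\end{itemize}
\end{proof}

\subsection{The standard position}

From now on
$$
\Delta=\{x=(x_0,\ldots,x_d)\in\RR_+^{d+1}:x_0+\cdots+x_d=1\},
$$
with volume normalised by $|\Delta|=1$. Let $o$ be its centroid and $o_j$ the centroid of the facet $\{x_j=0\}$. Put $v=v_\Delta$, and let $\Pi(x)$ be the product of the coordinates of $x$.

For fixed $\delta\in(0,1)$, the box $Q_\delta(x)=\{x'\in\Delta:(1-\delta)x\leq x'\leq(1+\delta)x\}$ is symmetric about $x$ and has volume of order $\Pi(x)$. The optimal set at $x$ lies in $\{x'\leq(d+1)x\}$. These facts and direct integration give
\begin{equation}\label{eq:Pi}
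v\asymp\Pi,\qquad |\{\Pi\leq s\}|\leq Cs\log^{d-1}(2+1/s),\qquad \int_\Delta e^{-cnv}\leq\frac{CL^{d-1}}n .
\end{equation}

Let $K$ be a convex body which is not a simplex. After an affine map, $\Delta$ is a simplex of least volume containing $K$. We call this the \emph{standard position}, and write $R=\Delta\setminus K$ and $\eps=\eps(K)=|R|$. By a theorem of Klee \cite{Klee}, a convex body contains the facet centroids of every circumscribed simplex of least volume. Thus
\begin{equation}\label{eq:Klee}
o_0,\ldots,o_d\in K,
\end{equation}
and $o$ is an interior point of $K$. Let $z$ maximise $\Pi$ on $\partial K$ and put $r=\Pi(z)>0$. The smooth convex body $\{\Pi\geq r\}$ lies in $K$ and touches $\partial K$ at $z$. Hence
\begin{equation}\label{eq:sandwich}
\{\Pi\geq r\}\subset K\subset\Big\{x:\sum_{i=0}^d\frac{x_i}{z_i}\geq d+1\Big\},
\qquad cr\leq\eps\leq Cr\log^{d-1}(1/r).
\end{equation}

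Let $\mu$ be the uniform probability measure on $\partial\Delta$. For $y\in\partial\Delta$ define $b(y)\geq0$ by $o+(y-o)/(1+b(y))\in\partial K$. As $1+b$ is the gauge of $K$, the function $b$ is convex on each facet, and $b(o_j)=0$. Moreover,
\begin{equation}\label{eq:radial}
\eps=\int\big(1-(1+b)^{-d}\big)\dint\mu,\qquad\text{and}\qquad \sup b\to0\ \text{ as }\eps\to0 .
\end{equation}

\subsection{A correlation inequality}

A function on a simplex is called \emph{symmetric} if it is invariant under permutations of the coordinates. The following is a strict version of an inequality of FKG type.

\begin{lemma}\label{lem:corr}
Let $N$ be bounded, convex and symmetric on $\Delta$. Let $\kappa>0$ and $\rho_0\in[\frac34,1)$. Assume that
$$
N\big(o_j+\rho_0(w-o_j)\big)\geq N\big(o_j+\tfrac12(w-o_j)\big)+\kappa
$$
for all $w$ in the relative boundary of the facet $\{x_j=0\}$. Let $b\geq0$ be bounded and convex on each facet, with $b(o_j)=0$ for all $j$. Then
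$$
\int bN\dint\mu\geq\Big(\int N\dint\mu+c\kappa(1-\rho_0)\Big)\int b\dint\mu .
$$
\end{lemma}

\begin{proof}
After averaging over all permutations, we may assume that $b$ is symmetric and work on one facet.

Up to a permutation, a uniform point in a simplex with centroid $o'$ can be written as $o'+\rho(w-o')$, where $w$ is uniform on a fixed facet and $\rho\in[0,1]$ is independent of $w$. A symmetric convex function is non-decreasing in $\rho$, and its conditional expectation given $w$ is symmetric and convex in $w$. By Chebyshev's inequality and induction on the dimension, any two such functions have non-negative covariance.

Consequently, the covariance of $b$ and $N$ is at least their expected conditional covariance given $w$. Fix $w$ and let $\rho'$ be an independent copy of $\rho$. If $\rho\geq\rho_0$ and $\rho'\leq\frac12$, then $b(\rho')\leq\frac23b(\rho)$ by convexity. So the conditional covariance is at least
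$$
\tfrac\kappa3\,\PP(\rho'\leq\tfrac12)\,\EE[b(\rho);\rho\geq\rho_0]\geq c\kappa(1-\rho_0)\,\EE b(\rho).\qedhere
$$
\end{proof}

\section{Bodies with small defect}\label{sec:small}

\begin{proposition}\label{prop:small}
If $n$ is large and $0<n\eps(K)\leq L^{-d}$, then $\V_n(K)\leq\V_n(\Delta)-c\eps(K)$.
\end{proposition}

\begin{proof}
Put $K$ in standard position. Let $\lambda_x$ be optimal for $\Delta$ at $x$. By Lemma \ref{lem:depth}(c), for almost all $x$ it is unique and $\nabla v(x)=-v(x)\nabla\lambda_x$. Define the convex symmetric function
$$
N(a)=\int_\Delta\varphi'(v(x))\,\lambda_x(a)_+\dint x,\qquad a\in\Delta .
$$
We have $v_K(x)\leq v(x)-\int_R(\lambda_x)_+$, where the last integral is at most $(d+1)\eps$. Insert this into Proposition \ref{prop:formula} and expand $\varphi$ around $v(x)$. By \eqref{eq:phi} and \eqref{eq:Pi},
$$
(1-\eps)\V_n(K)\leq\V_n(\Delta)-\int_RN+C\big(\eps+n^2\eps^2\big)\frac{L^{d-1}}n .
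$$
The last term is $o(\eps)$, and $\V_n(K)\leq1$. It therefore suffices to show
\begin{equation}\label{eq:goal}
\int_RN\geq(1+c)\eps .
\end{equation}
We need three properties of $N$.

\emph{(i) $N$ is Lipschitz with constant $CnL^{d-1}$.} The optimal set at $x$ has width at least $cv(x)$ in every direction, and $0\leq\lambda_x\leq d+1$ on it. Hence $|\nabla\lambda_x|\leq C/v(x)$. The claim follows from \eqref{eq:phi} and \eqref{eq:Pi}. We also see that $v$ is Lipschitz.

\emph{(ii) $\int N\dint\mu=1+o(1)$.} For Lipschitz $f$, the divergence theorem gives
$$
\int f\dint\mu=\int_\Delta\Big(f(a)+\frac1d\langle a-o,\nabla f(a)\rangle\Big)\dint a .
$$
For $f=(\lambda_x)_+$ this equals $v(x)-\frac1d\langle x-o,\nabla v(x)\rangle$. Multiply by $\varphi'(v(x))$, integrate, and use the same identity for $f=\varphi(v)$, which vanishes on $\partial\Delta$. We obtain $\int N\dint\mu=\int_\Delta v\varphi'(v)+\V_n(\Delta)=1+o(1)$.

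\emph{(iii) For every $M$ there is $\tau>0$ such that, for large $n$, we have $N(a)\geq M$ whenever $\Pi(a)\leq\tau/n$ and two coordinates of $a$ are at most $\tau$.} Let $a_0\geq\cdots\geq a_d$. Fix a small $\delta=\delta(d)$ and a large $A$, and put $\tau=\delta/A$. Let $a_i'=\max\{a_i,s\}$, with $s$ chosen such that $a_1'\cdots a_d'=1/(An)$. For large $n$ we have $s\leq\tau$. Consider the points $x\in\Delta$ with
$$
1\leq\frac{x_i}{a_i'}\leq1+\delta\quad(1\leq i\leq d-2),\qquad
1\leq\frac{x_{d-1}}{a_{d-1}'}\leq A,\qquad
A\leq\frac{x_{d-1}x_d}{a_{d-1}'a_d'}\leq2A .
$$
They form a set of volume at least $c(\log A)/n$. They satisfy $v(x)\asymp1/n$ and $a\leq(1+\frac1{2d})x$, so $\lambda_x(a)\geq\frac12$ by Lemma \ref{lem:depth}(b). Thus $N(a)\geq c\log A$, which proves (iii).

By (ii) and convexity, $N\leq C$ on each facet shrunk by the factor $\frac12$ about its centroid. By (iii), Lemma \ref{lem:corr} therefore applies with $\kappa=1$ and some $\rho_0=\rho_0(d)$. Denote the resulting constant $c\kappa(1-\rho_0)$ by $c_1$. Fix $M$ with $(1+c_1)(1-2/M)>1$, and take $\tau<1/d$ from (iii).

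The \emph{core} of a facet is the set where its $d$ remaining coordinates are all at least $\tau/2$. On the part of $R$ that is not projected radially into a core we have $N\geq M$, by \eqref{eq:sandwich}, \eqref{eq:radial} and (iii). If this part has volume at least $2\eps/M$, then \eqref{eq:goal} holds. Assume it does not.

On each facet let $\tilde b$ be the supremum of the affine functions supporting $b$ at points of the core. Since $b$ is non-negative and convex with $\int b\dint\mu\leq C\eps$, its values and subgradients on the core are $O(\eps)$. So $0\leq\tilde b\leq\min\{b,C\eps\}$, and $\tilde b=b$ on the core. The radial layer defined by $\tilde b$ lies in $R$. By (i), $N$ varies across it by at most $Cn\eps L^{d-1}=o(1)$. Lemma \ref{lem:corr} now gives
$$
\int_RN\geq d\int\tilde bN\dint\mu-o(\eps)\geq(1+c_1)\,d\int\tilde b\dint\mu-o(\eps)\geq(1+c_1)\Big(1-\frac2M\Big)\eps-o(\eps).
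$$
This proves \eqref{eq:goal}.
\end{proof}

\section{Bodies with critical defect}\label{sec:critical}

Put $H=L/(\log L)^3$.

\begin{proposition}\label{prop:critical}
If $n$ is large and $L^{-d}\leq n\eps(K)\leq e^H$, then $\M_n(K)\geq\M_n(\Delta)+cL^{-2d}/n$.
\end{proposition}

\begin{proof}
Put $K$ in standard position. By \eqref{eq:sandwich},
\begin{equation}\label{eq:nr}
L^{-2d}\leq nr\leq Ce^H=n^{o(1)} .
\end{equation}
We call a quantity \emph{negligible} if it is $O(L^{-3d}/n)$. Where $\Pi(x)\geq Cr$, the box $Q_{1/2}(x)$ lies in $K$, so $v_K(x)\geq c\Pi(x)$. Hence $\int_Ke^{-nv_K/4}\leq n^{-1+o(1)}$. By Proposition \ref{prop:formula} and \eqref{eq:phi},
\begin{equation}\label{eq:normalise}
\M_n(K)\geq\int_K\psi\Big(\frac{v_K}{1-\eps}\Big)\geq\int_K\psi(v_K)-n^{-2+o(1)} .
\end{equation}

\emph{Step 1: Cylindrical charts.} Let $\sigma=n^{-1/(4d)}$. Let $J$ consist of one or two indices, and let $D$ be the face $\{x_i=0,\ i\in J\}$ of $\Delta$. Write
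$$
x=\frac{(y,\zeta)}{1+\|\zeta\|_1},\qquad y\in D,\quad\zeta\in\RR_+^J .
$$
This projective change of coordinates turns $\Delta$ into $D\times\RR_+^J$ and $K$ into a closed convex set $\tilde K$. Normalise the measure on $D$ so that $\dint x=(1+\|\zeta\|_1)^{-d-1}\dint y\dint\zeta$. A function $f$ on $\Delta$ has barycentre $x$ if and only if its product with $(1+\|\zeta\|_1)^{-d-2}$ has the corresponding barycentre in the cylinder. If $x_i\leq\sigma$ for all $i\in J$, then in both pictures the optimal sets lie in $\{\|\zeta\|_1\leq C\sigma\}$, by Lemma \ref{lem:depth}(b). For such $x$ we thus have
\begin{equation}\label{eq:chart}
(1-C_0\sigma)\,v_{\tilde K}(y,\zeta)\leq v_K(x)\leq(1+C_0\sigma)\,v_{\tilde K}(y,\zeta),
\end{equation}
with $C_0=C_0(d)$. The same holds for $\Delta$ in place of $K$.

Now let $J=\{j\}$. Define $\ell(y)$ and the convex function $g(y)\in[0,\infty]$ by
$$
v_{D\times\RR_+}(y,\zeta)=\frac{\zeta}{n\ell(y)},\qquad g(y)=\inf\{\zeta:(y,\zeta)\in\tilde K\}.
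$$
We suppress their dependence on $j$. By \eqref{eq:Pi}, $\ell(y)\asymp1/(n\Pi(y))$, where $\Pi(y)$ is the product of the $d$ coordinates of $y$. Put $Y_j=\{y:\ell(y)\leq n^{-1/(3d)}\}$. Then $\int_{Y_j}\ell\dint y\leq CL^{d-1}/n$ by \eqref{eq:Pi}, and \eqref{eq:sandwich} gives
\begin{equation}\label{eq:g}
g(y)\leq Cnr\,\ell(y),\qquad \{y\}\times[g(y),1]\subset\tilde K\qquad(y\in Y_j).
\end{equation}
Consider the following subsets of $K$, on which $\zeta\leq\sigma$:
$$
G_j=\{y\in Y_j,\ g<\zeta\leq g+L^2\ell\},\qquad G_j'=\{y\in Y_j,\ g+\ell\leq\zeta\leq g+2\ell\}.
$$
On $G_j$ put $\rho_j=g/\zeta$ and $w_j=(1+C_0\sigma)(\zeta-g)/(n\ell)$. Lemma \ref{lem:fibre} and \eqref{eq:chart} show that
\begin{equation}\label{eq:wj}
v_K\leq w_j=(1+O(\sigma))(1-\rho_j)\,v\qquad\text{on }G_j .
\end{equation}
Let $\psi_j=\psi(w_j)$ on $G_j$ and $\psi_j=0$ elsewhere. Then $\psi_j\leq\psi(v_K)$ on $K$.

\emph{Step 2: Gluing the $d+1$ directions.} Define the weights
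$$
\alpha_j(x)=\frac{x_j^{-\gamma}}{x_0^{-\gamma}+\cdots+x_d^{-\gamma}},\qquad \gamma=\frac{16d^2\log L}L .
$$
Note that $\gamma H\to0$. Since the weights sum to one,
\begin{equation}\label{eq:Gamma}
\int_K\psi(v_K)=\mathcal G+\sum_j\int_K\alpha_j\psi_j,\qquad\text{where}\quad
\mathcal G=\sum_j\int_K\alpha_j\big(\psi(v_K)-\psi_j\big).
\end{equation}
All integrands in $\mathcal G$ are non-negative.

On the other hand, $\M_n(\Delta)=\sum_j\int_\Delta\alpha_j\psi(v)$. In the $j$th integral the following points make a negligible contribution.
\begin{itemize}
\item Points with $v\geq L^2/(2n)$, by \eqref{eq:phi}.
\item The remaining points with $x_j\geq n^{-1/(2d)}$. Their smallest coordinate is at most $n^{-3/(4d)}$, so $\alpha_j\leq n^{-\gamma/(4d)}=L^{-4d}$.
\item Points with $x_j<n^{-1/(2d)}$ and $y\notin Y_j$, since they satisfy $\Pi(x)\leq Cn^{-1-1/(6d)}$.
\item Points with $y\in Y_j$ and $\zeta<L^{-4d}\ell$.
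\end{itemize}
All other points satisfy $y\in Y_j$ and $L^{-4d}\ell\leq\zeta\leq L^2\ell$. We shift them by $g(y)$ into $G_j$. Factors $1+O(\sigma)$, in the density or in the argument of $\psi$, cause negligible errors. With \eqref{eq:normalise} and \eqref{eq:Gamma} we obtain
\begin{equation}\label{eq:balance}
\M_n(K)-\M_n(\Delta)\geq\mathcal G-\sum_j\mathcal L_j-O(L^{-3d}/n),
\end{equation}
where
$$
\mathcal L_j=\int_{Y_j}\int_{L^{-4d}\ell}^{L^2\ell}\big(\alpha_j(y,\zeta)-\alpha_j(y,\zeta+g)\big)\,\psi\Big(\frac\zeta{n\ell}\Big)\dint\zeta\dint y .
$$

\emph{Step 3: The losses $\mathcal L_j$ are small compared with $\mathcal G$.} We have $\zeta\partial_\zeta\alpha_j=-\gamma\alpha_j(1-\alpha_j)$. The interval $[L^{-4d}\ell,\,g+L^2\ell]$ has logarithmic length at most $2H$, so $\alpha_j(1-\alpha_j)$ varies on it by a factor $1+o(1)$. Considering $g\leq\ell$ and $g>\ell$ separately, we find
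$$
\int_{L^{-4d}\ell}^{L^2\ell}\log\Big(1+\frac g\zeta\Big)\psi\Big(\frac\zeta{n\ell}\Big)\dint\zeta\leq CH\min\{g,\ell\}\leq CH\int_{g+\ell}^{g+2\ell}\frac g\zeta\dint\zeta .
$$
Consequently,
\begin{equation}\label{eq:loss}
\mathcal L_j\leq C\gamma H\sum_{i\neq j}\int_{G_j'}\alpha_i\alpha_j\rho_j .
\end{equation}
We claim that for $i\neq j$, almost everywhere on $G_j'$,
\begin{equation}\label{eq:pair}
\big(\psi(v_K)-\psi_i\big)+\big(\psi(v_K)-\psi_j\big)\geq c\rho_j-C\sigma .
\end{equation}
Note that $1\leq nw_j\leq3$ on $G_j'$. If $x\notin G_i$, then $\psi_i=0$ and $\psi(v_K)\geq\psi(w_j)\geq c$, which suffices.

If $x\in G_i$, use the chart $J=\{i,j\}$. Rescale the planar section of $\tilde K$ through $x$ so that $x$ becomes $(1,1)$. By \eqref{eq:g}, it satisfies the assumptions of Lemma \ref{lem:planar}, with parameters $\rho_i$ and $\rho_j$. Lemmas \ref{lem:fibre} and \ref{lem:planar}, with \eqref{eq:chart} and \eqref{eq:wj}, give
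$$
v_K\leq(1+C\sigma)(1-c\rho_j)\max\{w_i,w_j\}.
$$
The interval $[v_K,\max\{w_i,w_j\}]$ contains $w_j$. Hence it meets $[\frac1{2n},\frac6n]$ in length at least $(c\rho_j-C\sigma)/n$. Since $\varphi'\geq cn$ there, \eqref{eq:pair} follows.

By \eqref{eq:loss} and \eqref{eq:pair}, $\sum_j\mathcal L_j$ is at most $C\gamma H\mathcal G$ plus a negligible term. So \eqref{eq:balance} becomes
\begin{equation}\label{eq:half}
\M_n(K)-\M_n(\Delta)\geq\tfrac12\mathcal G-O(L^{-3d}/n).
\end{equation}

\emph{Step 4: A place where $g$ is not affine.} Let $z_j$ be the smallest coordinate of the point $z$ from \eqref{eq:sandwich}, and let $z$ correspond to $(y^0,\zeta^0)$ in the chart $\{j\}$. By \eqref{eq:sandwich},
$$
g(y^0)=\zeta^0\asymp nr\,\ell(y^0),\qquad \zeta^0\leq Cr^{1/d},\qquad \zeta^0\leq s_0:=\min_iy_i^0 .
$$
In view of \eqref{eq:nr}, $\ell(y^0)\leq n^{-1/d+o(1)}$. Thus all $y\geq y^0/(4d)$ belong to $Y_j$.

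Put $y^s=(1-s)y^0+so_j$ and $\chi(s)=g(y^s)/g(y^0)$. This function is convex and non-negative, with $\chi(0)=1$. By \eqref{eq:Klee} we have $\chi(1)=0$, and \eqref{eq:g} gives $\chi(s)\leq C\Pi(y^0)/\Pi(y^s)\leq Cs_0/s$ for $s\leq1$. Hence $\chi(s_1)\leq1/(8d)$ for $s_1=\min\{1,Cs_0\}$ with a suitable $C$.

Let $s_2=(1+\frac1{2d})s_1$. On $[0,s_2]$ we have $y^0/(2d)\leq y^s\leq Cy^0$. The mean slope of $\chi$ is at most $-3/(4s_1)$ on $[0,s_1]$, and at least $-1/(4s_1)$ on $[s_1,s_2]$. Divide $[0,s_2]$ into a large but fixed number of equal steps. Then one of the second differences of $\chi$ is at least $c$. With $\delta=1/(20d)$, we obtain a point $y^*\asymp y^0$ and points $y^\pm\in Q_\delta(y^*)$ with midpoint $y^*$ such that
\begin{equation}\label{eq:second}
g(y^-)+g(y^+)-2g(y^*)\geq cnr\,\ell(y^0).
\end{equation}
Here the boxes $Q_\delta$ are taken in the facet $D$.

\emph{Step 5: A lower bound for $\mathcal G$.} Let $x\in G_j'$ correspond to $(y',g(y')+\zeta')$ with $y'\in Q_\delta(y^*)$. These points form a set of volume at least $c/n$. On this set $x_j\leq CL^{2d}\min_ix_i$, so $\alpha_j\geq c$.

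Let $a$ be an affine function supporting $g$ at $y'$. By \eqref{eq:second}, the non-negative convex function $g-a$ is at least $cnr\,\ell(y^0)$ at one of the points $y^\pm$. By convexity, the same holds on half of the corresponding box $Q_\delta(y^\pm)$.

By Lemma \ref{lem:depth}(c), an optimal function for $D\times\RR_+$ at $(y',\zeta')$ has the form $\lambda_0(y)-\zeta/\zeta'$. By Lemma \ref{lem:depth}(b), $\lambda_0\geq1$ on $Q_\delta(y^\pm)$. We use $\lambda_0(y)-(\zeta-a(y))/\zeta'$ as a test function for $\tilde K$ and integrate over $\zeta\geq g(y)$. This gives
$$
v_{\tilde K}\big(y',g(y')+\zeta'\big)\leq\frac{\zeta'}2\int_D\Big(\lambda_0-\frac{g-a}{\zeta'}\Big)_+^2\dint y
\leq\frac{\zeta'}2\int_D(\lambda_0)_+^2\dint y-\frac cn\min\{1,nr\}.
$$
The first term on the right equals $\zeta'/(n\ell(y'))$. Thus $v_K(x)\leq w_j(x)-c\min\{1,nr\}/n$, and so $\psi(v_K)-\psi_j\geq cL^{-2d}$ at $x$. It follows that $\mathcal G\geq cL^{-2d}/n$. Together with \eqref{eq:half}, this proves the proposition.
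\end{proof}

\section{Bodies with large defect}\label{sec:large}

For a convex body $K$ put $W_t=\{x\in K:u_K(x)\leq t\}$. We interpret $\log_+^0a$ as the indicator of $a\geq1$.

By Straszewicz's theorem, a convex body has at least $d+1$ exposed points, and at least $d+2$ if it is not a simplex. Distinct exposed points give disjoint caps, and these persist under small perturbations of the body. By compactness in John's position, every $K$ therefore has $d+1$ disjoint caps of volume at least $c|K|$. If $\eps(K)\geq\eps_0>0$, it has $d+2$ disjoint caps of volume at least $c(d,\eps_0)|K|$.

\begin{lemma}\label{lem:cap}
For every convex body $K\subset\RR^d$, every cap $B$ of $K$ and every $t>0$,
$$
|W_t\cap B|\geq\frac t{(d-1)!}\log_+^{d-1}\frac{c|B|}t,\qquad
|W_t|\geq\frac{(d+1)t}{(d-1)!}\log_+^{d-1}\frac{c|K|}t .
$$
\end{lemma}

\begin{proof}
The second bound follows from the first by taking $d+1$ disjoint caps. Both hold in dimension one, where $u_K$ is the distance to the nearer endpoint. We proceed by induction.

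Choose volume-preserving affine coordinates with first coordinate $h$ such that $\min_Kh=0$ and $B=K\cap\{h\leq h_1\}$, where $h_1\leq\max_Kh$. Lemma \ref{lem:fibre} with $D=\RR_+$, together with \eqref{eq:orthant}, gives $u_K\leq h\,u_{K(h)}$ on the section $K(h)$. By Brunn's theorem, $h|K(h)|\geq(h/h_1)^d|B|$ for $h\leq h_1/2$. For these $h$, the induction hypothesis yields
\begin{equation}\label{eq:slice}
|W_t\cap K(h)|\geq m(h):=\frac d{(d-2)!}\,\frac th\,\log_+^{d-2}\Big(\frac{c\,(h/h_1)^d|B|}t\Big),
\end{equation}
with some $c\leq1$. The integral of $m$ over $(0,h_1/2)$ is the asserted bound.
\end{proof}

The constant $d+1$ is the one attained by simplices. We now improve it.

\begin{lemma}\label{lem:gain}
For all $d\geq2$ and $p\geq1$ there are $q$ and $\Lambda_0$ with the following property. If $\Lambda=\log(|K|/t)\geq\Lambda_0$ and $\eps(K)\geq\exp(-\Lambda+\Lambda/\log^p\Lambda)$, then
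$$
|W_t|\geq\big(d+1+\log^{-q}\Lambda\big)\,U,\qquad\text{where}\quad U=\frac{t\Lambda^{d-1}}{(d-1)!}.
$$
\end{lemma}

\begin{proof}
We use induction on $d$. Put $\theta=\log^{-p}\Lambda$ and $\eta=\theta^d$. By Lemma \ref{lem:cap}, for $0<a\leq1$ every cap $B$ satisfies
\begin{equation}\label{eq:worth}
|B|\geq cte^{a\Lambda}\quad\Longrightarrow\quad|W_t\cap B|\geq\big(a^{d-1}-O(1/\Lambda)\big)U .
\end{equation}
Set $A=2(2d)^d$ and $\tau=1/(5(A^d+d))$, and let $\eps_0=\eps_0(d)$ be sufficiently small. If $\eps(K)\geq\eps_0$, we conclude by applying \eqref{eq:worth} to $d+2$ disjoint caps.

Otherwise put $K$ in standard position, with $z_0\geq\cdots\geq z_d$. By \eqref{eq:sandwich}, $r\geq te^{\theta\Lambda/2}$. The $d$ caps $K\cap\{x_i\geq1-\frac1{3d}\}$, $i\geq1$, are disjoint, have volume at least $c$, and avoid $\{x_0\geq\frac1{2d}\}$. So it suffices to prove, for some $q$,
\begin{equation}\label{eq:end}
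\big|W_t\cap\{x_0\geq\tfrac1{2d}\}\big|\geq(1+\log^{-q}\Lambda)\,U .
\end{equation}

\emph{Case 1: $z_1\leq\tau$.} Consider the cap
$$
B'=K\cap\Big\{\frac{x_1}{A^dz_1}+A\sum_{i\geq2}\frac{x_i}{z_i}\leq1\Big\}\subset\{x_0\geq\tfrac45\}.
$$
The box on which each of these $d$ summands lies in $[\frac1{2d},\frac1d]$ is contained in $\{\Pi\geq r\}$. Hence $|B'|\geq cr$. Since $z_0\geq\frac45$, \eqref{eq:sandwich} shows that $x_1/z_1\geq d+1-\frac54-\frac1A\geq\frac32$ on $B'$.

Let $f=x_1+\frac1{4d}\sum_{i\geq2}x_i$ and $h=f-\min_Kf$. As $z\in K$ and $f(z)\leq\frac54z_1$, we have
$$
z_1/4\leq h\leq(A^d+1)z_1\qquad\text{on }B'.
$$
Apply \eqref{eq:slice} to the cap $B=K\cap\{f\leq\frac1{12d}\}\subset\{x_0\geq\frac23\}$, which has volume at least $c$. Omitting the displayed range of $h$ from the integral of $m$ costs only $O(U/\Lambda)$. We may then add the contribution \eqref{eq:worth} of $B'$. The total is at least $(1+(\theta/2)^{d-1}-O(1/\Lambda))U$, which gives \eqref{eq:end}.

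For the other two cases, note that $z_0\geq(1-z_d)/d$ and that $z_d\leq r^{1/(d+1)}$ is small. Thus \eqref{eq:sandwich} implies
\begin{equation}\label{eq:cut}
\sum_{i\geq1}\frac{x_i}{z_i}\geq\frac34\qquad\text{on }K .
\end{equation}

\emph{Case 2: $z_{d-1}\geq e^{-\eta\Lambda}$.} For $j=1,\ldots,d$ let
$$
B_j=K\cap\Big\{x_j\leq\frac{z_j}{2d}\Big(x_0-\frac1{2d}\Big)\Big\}\subset\{x_0\geq\tfrac1{2d}\}.
$$
Since $z_j\geq r$, the set $K\cap\{x_j\leq Cz_j\}$ has volume at least $cz_j$, by \eqref{eq:sandwich}. Its image under a homothety with centre $o_j$ and a small constant ratio lies in $B_j$. Hence $|B_j|\geq cz_j$. By \eqref{eq:cut}, no point belongs to all $d$ of these caps. So the left-hand side of \eqref{eq:end} is at least
$$
\frac1{d-1}\sum_{j=1}^d|W_t\cap B_j|\geq\Big((1-\eta)^{d-1}+\frac{(\theta/2)^{d-1}}{d-1}-O(1/\Lambda)\Big)U\geq(1+\theta^d)U .
$$

\emph{Case 3: $z_1>\tau$ and $z_{d-1}<e^{-\eta\Lambda}$.} This case cannot occur for $d=2$, which starts the induction. Let $e^{-\eta\Lambda/(2d)}\leq a\leq\tau/(4d)$. In the coordinates $w_i=x_i/a$, $i\geq1$, the section $K\cap\{x_0=1-a\}$ becomes a convex subset $P$ of the standard $(d-1)$-simplex $\Delta'$. It contains $\{\Pi(w)\geq2r/a^d\}$, so
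$$
|\Delta'\setminus P|\leq s:=Cre^{\eta\Lambda/2}\Lambda^d .
$$
Since $z_d\geq r/z_{d-1}\geq re^{\eta\Lambda}$, we have $s=o(z_d)$ as $\Lambda\to\infty$.

Let $S$ be a simplex of least volume containing $P$. The symmetric difference of $S$ and $\Delta'$ has volume at most $2s=o(1)$, so the vertices of $S$ are close to those of $\Delta'$. Over a fixed neighbourhood of each facet centroid of $\Delta'$, the corresponding facet of $S$ is the graph of an affine function of $L^1$-norm $O(s)$. Its coefficients are then $O(s)$, and therefore $S\supset\{w:\min_iw_i\geq Cs\}$. In particular, $S$ contains the box $\{z_i/4\leq w_i\leq z_i/2,\ i\geq2\}$. This box has volume at least $cr$, and it misses $P$ by \eqref{eq:cut}. We conclude that $\eps(P)\geq cr$.

Now use \eqref{eq:slice} for $B=K\cap\{x_0\geq\frac23\}$ and $h=\max_Kx_0-x_0$. As $r\leq z_{d-1}z_d\leq e^{-2\eta\Lambda}$, we have $1-\max_Kx_0\leq Cr^{1/d}=o(a)$. So the above section is $K(h)$ with $h=(1+o(1))a$. The number $\Lambda'=\log(h|K(h)|/t)$ lies between $(1-\eta)\Lambda$ and $\Lambda+C$, and hence
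$$
\eps(K(h))\geq cr\geq\exp\big(-\Lambda'+\Lambda'/\log^{p+1}\Lambda'\big).
$$
The induction hypothesis, applied to $K(h)$ and $t/h$, improves \eqref{eq:slice} to
$$
|W_t\cap K(h)|\geq m(h)+c\,\frac th\,\Lambda^{d-2}\log^{-q'}\Lambda
$$
for some $q'$. These values of $h$ fill an interval of logarithmic length at least $c\eta\Lambda$. Integration gives \eqref{eq:end}.
\end{proof}

\begin{proposition}\label{prop:large}
If $n$ is large and $n\eps(K)\geq e^H$, then $\M_n(K)\geq\M_n(\Delta)+1/n$.
\end{proposition}

\begin{proof}
Let $|K|=1$. By Proposition \ref{prop:formula}, $\M_n(K)=\int_0^1\varphi'(s)|W_{s/\omega_d}|\dint s$. For $1/(nL)\leq s\leq L/n$, Lemma \ref{lem:gain} applies with $p=4$ and $\Lambda=L+O(\log L)$. The integral of $s\varphi'(s)$ over this range is $(d+1+O(1/L))/n$. Hence
$$
\M_n(K)\geq\Big(\frac{(d+1)^2}{(d-1)!\,\omega_d}+c\log^{-q}L\Big)\frac{L^{d-1}}n .
$$
The first constant equals $d/(d+1)^{d-2}$, so the claim follows from \eqref{eq:AW}.
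\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local} and of the corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Propositions \ref{prop:small}, \ref{prop:critical} and \ref{prop:large} cover all positive values of $\eps(K)$. In each of them, the required size of $n$ depends only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Theorem \ref{thm:main}, only finitely many $n$ remain. We may therefore fix $n$ and let constants depend on it. For uniform points $X_i$ in $\Delta$, put $N(x)=\EE|[x,X_2,\ldots,X_n]|$. This function is continuous and symmetric, and the volume under the expectation is convex in $x$. Given any segment in $\Delta$, with positive probability a facet hyperplane of $[X_2,\ldots,X_n]$ separates its endpoints; for $n=d+1$ we take the affine hull of these points instead. On this event the volume is not affine along the segment. Hence $N$ is strictly convex. By compactness, Lemma \ref{lem:corr} applies with $\rho_0=\frac34$ and some $\kappa>0$.

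For any convex body $K\subset\Delta$ with $R=\Delta\setminus K$ of small volume $\eps$, inclusion--exclusion gives
$$
\V_n(K)=\V_n(\Delta)-n\int_R(N-\bar N)+O(\eps^2),\qquad \bar N=\frac{n+1}n\V_n(\Delta).
$$
Taking $K=o+s(\Delta-o)$ with $s\uparrow1$ shows that $\bar N=\int N\dint\mu$. For $K$ in standard position, \eqref{eq:radial} and Lemma \ref{lem:corr} then give
$$
\int_R(N-\bar N)=d\int b\,(N-\bar N)\dint\mu+o(\eps)\geq c\eps
$$
for all sufficiently small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vertices}]
Combine Theorem \ref{thm:main} with Efron's identity $\EE\mathbf f_0(K_n)=n\M_{n-1}(K)$, see \cite{Efron}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
Constants may now depend on $p$. Put $D_K=1-|K_n|/|K|$ and $f(s)=(1-s)^p-1+ps$. On $[0,1]$ the function $f$ is non-decreasing and $0\leq f(s)\leq Cs^2$. Let $K$ be in standard position and put $\delta=\M_n(K)-\M_n(\Delta)>0$. It suffices to show that $\EE f(D_K)-\EE f(D_\Delta)\leq o(\delta)$.

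Groemer's theorem and the asymptotics for the ball (see \cite{BaranyLarman}) give $\M_m(K)\leq Cm^{-2/(d+1)}$ for all $K$. Split the sample into $\lfloor\sqrt n\rfloor$ groups and apply Markov's inequality to each. This yields $\PP(D_K>Cn^{-1/(d+1)})\leq2^{-\lfloor\sqrt n\rfloor}$. With \eqref{eq:AW} we get
$$
\EE f(D_K)\leq Cn^{-1/(d+1)}\big(\delta+L^{d-1}/n\big),
$$
and the same bound with $\delta=0$ for $\Delta$. If $n\eps\geq L^{-2d}$, this is $o(\delta)$ by Theorem \ref{thm:main}.

Otherwise $\delta\geq c\eps$. A sample from $\Delta$ lies in $K$ with probability $(1-\eps)^n$, and on this event $D_K\leq D_\Delta$. Hence $\EE f(D_K)\leq(1-\eps)^{-n}\EE f(D_\Delta)\leq\EE f(D_\Delta)+o(\eps)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW} F. Affentranger and J.\,A. Wieacker, On the convex hull of uniform random points in a simple $d$-polytope, \emph{Discrete Comput. Geom.} 6 (1991), 291--305.

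\bibitem{Aiger} D. Aiger, Monotonicity of expected face numbers of random polytopes in $\RR^3$, arXiv:2612.05819 (2026).

\bibitem{BaranyBuchta} I. B\'ar\'any and C. Buchta, Random polytopes in a convex polytope, independence of shape, and concentration of vertices, \emph{Math. Ann.} 297 (1993), 467--497.

\bibitem{BaranyLarman} I. B\'ar\'any and D.\,G. Larman, Convex bodies, economic cap coverings, random polytopes, \emph{Mathematika} 35 (1988), 274--291.

\bibitem{Blaschke} W. Blaschke, \"Uber affine Geometrie XI: L\"osung des ``Vierpunktproblems'' von Sylvester aus der Theorie der geometrischen Wahrscheinlichkeiten, \emph{Leipziger Berichte} 69 (1917), 436--453.

\bibitem{BuchtaReitzner} C. Buchta and M. Reitzner, The convex hull of random points in a tetrahedron: solution of Blaschke's problem and more general results, \emph{J. Reine Angew. Math.} 536 (2001), 1--29.

\bibitem{CCG} S. Campi, A. Colesanti and P. Gronchi, A note on Sylvester's problem for random polytopes in a convex body, \emph{Rend. Istit. Mat. Univ. Trieste} 31 (1999), 79--94.

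\bibitem{DallaLarman} L. Dalla and D.\,G. Larman, Volumes of a random polytope in a convex set, in: \emph{Applied Geometry and Discrete Mathematics}, Amer. Math. Soc., 1991, 175--180.

\bibitem{Efron} B. Efron, The convex hull of a random set of points, \emph{Biometrika} 52 (1965), 331--343.

\bibitem{Giannopoulos} A. Giannopoulos, On the mean value of the area of a random polygon in a plane convex body, \emph{Mathematika} 39 (1992), 279--290.

\bibitem{Groemer} H. Groemer, On the mean value of the volume of a random polytope in a convex set, \emph{Arch. Math.} 25 (1974), 86--90.

\bibitem{HSW} H. Huang, B.\,A. Slomka and E.\,M. Werner, Ulam floating bodies, \emph{J. Lond. Math. Soc.} 100 (2019), 425--446.

\bibitem{KTT} Z. Kabluchko, D. Temesvari and C. Th\"ale, Expected intrinsic volumes and facet numbers of random beta-polytopes, \emph{Math. Nachr.} 292 (2019), 79--105.

\bibitem{KlartagLehec} B. Klartag and J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, \emph{Geom. Funct. Anal.} 35 (2025).

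\bibitem{Klee} V. Klee, Facet-centroids and volume minimization, \emph{Studia Sci. Math. Hungar.} 21 (1986), 143--147.

\bibitem{KoshevoyMosler} G. Koshevoy and K. Mosler, Zonoid trimming for multivariate distributions, \emph{Ann. Statist.} 25 (1997), 1998--2017.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
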